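\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notn}[thm]{Notation}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator*{\avg}{avg}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\meas}{meas}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Cent}{C}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fz}{\mathfrak z}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fj}{\mathfrak j}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fu}{\mathfrak u}
\newcommand{\HH}{\mathcal H}
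\newcommand{\EE}{\mathcal E}
\newcommand{\OO}{\mathcal O}
\newcommand{\VV}{\mathcal V}
\newcommand{\WW}{\mathcal W}
\newcommand{\ul}{\underline}

\title[Asymptotic expansions in every residual characteristic]{Jordan decomposition and explicit asymptotic expansions in every residual characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a connected, reductive group over a finite extension of $\mathbb Q_p$. We impose no condition on $p$ or on the ramification of $G$. For each twisted Levi subgroup $G'$, tame or wild, we construct a support-preserving Hecke-algebra isomorphism that turns a representation of $G'$ of bounded level, twisted by a sufficiently generic character, into a representation of $G$. We show that every Bernstein block of $G$ arises in this way from one of a finite list of blocks. We then compute the resulting characters around an arbitrary semisimple element, on a neighbourhood that does not depend on the representation. They are given by Kim--Murnaghan-type expansions, whose coefficients are those of local character expansions on $G'$, multiplied by values of the generic character and of a Weil character.
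\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation}

Near the identity, a tempered character of a real reductive group is the Fourier transform of a finite combination of orbital integrals with a common semisimple part \cite{rossmann}. Harish-Chandra's Lefschetz principle asks for a $p$-adic counterpart. The local character expansion \cite{howe:germs,hc} is one, and it holds for every $p$. However, it involves only nilpotent orbits, it is valid on a neighbourhood that shrinks as the representation gets deeper, and it comes with no way to compute its coefficients.

When $p$ is large, these defects have been repaired. Yu's construction \cite{yu} builds representations of $G$ from generic characters and depth-$0$ representations of tame, twisted Levi subgroups. It is exhaustive \cite{kim,fintzen}, and it is governed by Hecke-algebra isomorphisms \cite{afmo}, even integrally \cite{dat-fintzen}. Building on DeBacker's homogeneity theorem \cite{debacker}, Kim and Murnaghan \cite{km1,km2} found expansions in terms of non-nilpotent orbits. Spice \cite{spice1,spice2} moved their centre to a semisimple element $\gamma$, and computed their coefficients inductively for tame supercuspidal representations. His formul{\ae} underlie the stability and endoscopic identities of \cite{fks}.

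All of this rests on tameness, and the exhaustion and character theorems exclude small primes. For small $p$ there are classifications for particular families of groups \cite{bk:gln,stevens}, and a growing supply of constructions \cite{fintzen-schwein,takaya,lny}. For a general group we know of no construction in the literature that has been shown to be exhaustive, and of no character formula that applies to all representations.

In this paper we give both, for all $G$ and all $p$, in characteristic $0$. The price is that ``depth $0$'' must be replaced by ``bounded depth''. Wild twisted Levi subgroups can then be treated exactly like tame ones, and everything that is peculiar to small $p$ is confined to finitely many blocks. There are three main results.

\emph{Construction} (Theorem \ref{thm:hecke}). Let $G'$ be any twisted Levi subgroup, $K$ a small compact, open subgroup of $G'$, and $\chi$ a character of $G'$ whose differential $Z$ is sufficiently generic. Then the Hecke algebra of $(G',K)$ is, up to a matrix factor, a Hecke algebra of $G$. Thus each irreducible representation $\sigma$ of $G'$ with a $K$-fixed vector gives an irreducible representation $\pi=\pi_Z(\sigma\otimes\chi)$ of $G$.

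\emph{Exhaustion} (Theorem \ref{thm:exhaust}). Finitely many pairs $(G',K)$ account for all Bernstein blocks of $G$. In particular, the supercuspidal representations of $G$ fall into finitely many families, in each of which $\sigma$ is fixed and only $\chi$ varies.

\emph{Characters} (Theorem \ref{thm:char}). For a semisimple $\gamma\in G$ with connected centraliser $H$, we have
\[
\Theta_\pi(\gamma\exp Y)=\sum_g \WW_Z(g\gamma g^{-1})\,\chi(g\gamma g^{-1})\sum_{\OO'}c_{\OO'}(\sigma,g\gamma g^{-1})\,\hat\mu_{Hg^{-1}\cdot(Z+\OO')}(Y)
\]
on a neighbourhood of $0$ that is independent of $\chi$ and $\sigma$. Here $g$ runs over the double cosets in $G'\backslash G/H$ that conjugate $\gamma$ into $G'$, the $c_{\OO'}$ are the coefficients of the local character expansion of $\sigma$, and $\WW_Z$ is a Weil character.

We do not compute the bounds that occur, and we say nothing new about the finitely many blocks from which the others are built. Where the tame theory applies, it is sharper in both respects.

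\subsection{Structure of the paper}

In \S\ref{sec:notn}, we fix notation and record a form of Hensel's lemma. In \S\ref{sec:groups}, we attach to $Z$ a norm on the complement $W$ of $\fg'$ in $\fg$, and use it to define a type $(J,\theta)$. This is modelled on the groups $J_+$ of \cite{yu}, except that it treats all the sizes of roots at once, and leaves a bounded margin to absorb the effects of wild ramification.

In \S\ref{sec:hecke}, we prove the Hecke-algebra isomorphism. Such isomorphisms go back to Howe and Moy \cite{howe-moy}. Ours is an analogue, for highly generic $Z$, of the one conjectured in \cite[Conjecture 17.7]{yu} and called for in \cite{spice1}. The point is that, when measured with our norm, $G$ is very close to the semi-direct product of $G'$ with a Heisenberg group. Relations of bounded length therefore pass from one group to the other, and these suffice because Hecke algebras are finitely presented. We have borrowed this use of finite presentation from Kazhdan's work on close local fields \cite{kazhdan}.

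In \S\ref{sec:exist}, we replace the homogeneity theorems of \cite{debacker,km1} by Proposition \ref{prop:howe}, which is less precise but needs no hypothesis. Its proof combines Howe's finiteness argument \cite{howe:germs}, \cite[\S13]{hc} with Harish-Chandra's semisimple descent. It shows that an invariant distribution is determined by certain sample values, which we compute for characters in Proposition \ref{prop:sample}. The strategy of checking an expansion by sampling it, and of comparing samples on $G$ and $G'$, is taken from \cite{km1,km2,spice1}. The same samples prove exhaustion in \S\ref{sec:exhaust}. We deduce the character formula in \S\ref{sec:compute}.

\section{Notation and definitions}\label{sec:notn}

\subsection{Representations and function spaces}

Throughout, $k$ is a finite extension of $\mathbb Q_p$, with ring of integers $\mathfrak o$ and residue field of order $q$, and $\psi$ is a non-trivial character of $k$. Lattices are $\mathfrak o$-lattices. We write $\avg$ for the mean value over a compact set. Representations are smooth and complex.

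Let $G$ be a connected, reductive $k$-group. We use the same letter for a group and its rational points, and the corresponding Fraktur letter for its Lie algebra. We write $g\cdot X$ for the adjoint action. The Hecke algebra $\HH(G)$ is regarded as an ideal in the algebra of compactly supported distributions, in which $g$ stands for the point mass at $g$. If $\theta$ is a character of a compact, open subgroup $J$, then $e_{J,\theta}=\avg_{j\in J}\theta(j)^{-1}j$ is the corresponding idempotent.

Fix a non-degenerate, invariant, symmetric bilinear form $B$ on $\fg$, and put $\psi_X(Y)=\psi(B(X,Y))$. A subspace on which $B$ is non-degenerate is given its self-dual measure, and for a lattice $L$ in it we write $L^\perp$ for the dual lattice, in that subspace, with respect to $\psi\circ B$. For a distribution $T$ and a compact, open set $C$, we write $T(C)$ for the mass of $C$. The Fourier transform $\hat T$ is the generalised function determined by
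\begin{equation}\label{eq:fourier}
T(X+L^\perp)=\avg_{Y\in L}\hat T(Y)\psi_{-X}(Y).
\end{equation}
An adjoint orbit $\OO$ carries the measure $\mu_\OO$ that is self-dual, on the tangent space at $X$, for $\psi_X([\cdot,\cdot])$. It defines a distribution \cite{rao}, whose Fourier transform is locally integrable, and locally constant on the regular set \cite[Theorem 4.4]{hc}.

We use the exponential map only on a fixed $G$-invariant neighbourhood of $0$ on which it is injective and equivariant. The degree-$n$ part of the Baker--Campbell--Hausdorff (BCH) series is a combination of Lie monomials with coefficients in $p^{1-n}\mathbb Z_p$ \cite[Chapter II, \S8]{bourbaki}. We call a map of a lattice to itself a \emph{small perturbation of the identity} if, in coordinates, it differs from the identity by a power series whose coefficients lie in $p\mathfrak o$ and tend to $0$. Such a map is a measure-preserving bijection. In particular, a small lattice $\fa$ with $[\fa,\fa]\subseteq p^2\fa$ exponentiates to a group, compatibly with Haar measures.

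\subsection{Characters}

Let $\gamma\in G$ be semisimple, and put $H=\Cent_G(\gamma)^\circ$. We recall Harish-Chandra's results \cite[\S\S16, 18]{hc}. The character $\Theta_\pi$ of an irreducible representation is a locally integrable function. So is $Y\mapsto\Theta_\pi(\gamma\exp Y)$, on an open and closed, $H$-invariant neighbourhood of $0$ in $\fh$ that does not depend on $\pi$. We write $T_{\pi,\gamma}$ for the invariant distribution on $\fh$ whose Fourier transform is this function, extended by $0$. There are unique numbers $c_\OO(\pi,\gamma)$, indexed by the nilpotent $H$-orbits in $\fh$, such that
\begin{equation}\label{eq:lce}
\Theta_\pi(\gamma\exp Y)=\sum_\OO c_\OO(\pi,\gamma)\hat\mu_\OO(Y)
\end{equation}
for $Y$ near $0$.

Lemma \ref{lem:lce} is well known. We apply it to the representations $\sigma$ of bounded level.

\begin{lem}\label{lem:lce}
If $K$ is a compact, open subgroup of $G$, then \eqref{eq:lce} holds on a single neighbourhood of $0$ for all irreducible $\pi$ with $\pi^K\ne0$.
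\end{lem}

\begin{proof}
These $\pi$ lie in finitely many blocks. By \cite[\S3]{bdk}, their characters are combinations of the characters parabolically induced from the unramified twists of finitely many representations. On a compact set, such an induced character is a Laurent polynomial of bounded degree in the twist. Thus the restrictions of the $\Theta_\pi$ to a compact neighbourhood of $\gamma$ span a finite-dimensional space, and we need only apply \eqref{eq:lce} to finitely many $\pi$.
\end{proof}

\subsection{Twisted Levi subgroups and generic elements}

A \emph{twisted Levi subgroup} of $G$ is the centraliser $G'$ of a semisimple element of $\fg$. Such a group is connected and reductive, and there are finitely many up to conjugacy. We do not require it to be tame. Write $\fz'$ for the centre of $\fg'$, and $W$ for the orthogonal complement of $\fg'$ in $\fg$.

\begin{defn}
For $Z\in\fz'$, let $m(Z)$ be the least absolute value of an eigenvalue of $\ad Z$ on $W$, or $\infty$ if $W=0$. Thus $m(Z)>0$ exactly when $\Cent_G(Z)=G'$. A statement holds for \emph{sufficiently generic} $Z$ if it holds whenever $m(Z)$ exceeds some constant. A sequence $(Z_n)$ is \emph{increasingly generic} if $m(Z_n)\to\infty$.
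\end{defn}

We place no upper bound on the ratios of the eigenvalues. Constants, and the words ``bounded'' and ``small'', are always understood to be independent of $Z$.

Let $\fg'_{\mathrm{reg}}$ be the set of $X\in\fg'$ such that $\ad X$ is invertible on $W$. The action map $G\times\fg'_{\mathrm{reg}}\to\fg$ is submersive, so an invariant distribution $T$ on $\fg$, regarded as a generalised function, has a restriction $T|_{\fg'}$. This is a $G'$-invariant distribution on $\fg'_{\mathrm{reg}}$. Lemma \ref{lem:hensel} computes it.

\begin{lem}\label{lem:hensel}
Let $X\in\fg'_{\mathrm{reg}}$, let $\fu\subseteq W$ and $L'\subseteq\fg'$ be lattices with $\fu$ small, and put $L=L'\oplus[\fu,X]$. Suppose that $[\fu,L]\subseteq p^2L$. Then $(w,Y)\mapsto\exp(w)\cdot(X+Y)$ is a bijection $\fu\times L'\to X+L$, and, for every invariant distribution $T$,
\[
T(X+L)=\meas([\fu,X])\,T|_{\fg'}(X+L').
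\]
\end{lem}

\begin{proof}
Since $[\fu,L']\subseteq p^2[\fu,X]$, the coset $X+L'$ lies in $\fg'_{\mathrm{reg}}$. With $v=[w,X]$, we have
\[
\exp(w)\cdot(X+Y)-X=Y+v+\sum_{n\ge1}(\ad w)^n\Bigl(\frac Y{n!}+\frac v{(n+1)!}\Bigr).
\]
As a function of $Y+v\in L$, this is a small perturbation of the identity. Both claims follow.
\end{proof}

\begin{rem}\label{rem:hensel}
Fix a lattice $L=L'\oplus L_W$, and suppose that $X_n\in\fg'_{\mathrm{reg}}$ satisfy $(\ad X_n|_W)^{-1}\to0$. Then Lemma \ref{lem:hensel} applies to $X_n$ and $L$ for large $n$, and the conjugating elements $\exp(w)$ tend to $1$. In particular, they eventually preserve any given lattice.
\end{rem}

Lemma \ref{lem:conj} plays the role of the genericity conditions in \cite[\S8]{yu}.

\begin{lem}\label{lem:conj}
Let $(Z_n)$ and $(Z_n'')$ be increasingly generic for $G'$ and $G''$. Suppose that
\[
g_n\cdot(Z''_n+Y''_n)=Z_n+Y_n,
\]
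with $g_n\in G$, and with $Y_n\in\fg'$ and $Y''_n\in\fg''$ bounded.
\begin{enumerate}
\item For large $n$, we have $g_nG''g_n^{-1}=G'$. These $g_n$ lie in finitely many cosets $G'g$, and $g_n\cdot Z''_n-Z_n$ is bounded.
\item If $G''=G'$ and $Z''_n=Z_n$, then $g_n\in G'$ for large $n$.
\end{enumerate}
\end{lem}

\begin{proof}
The eigenvalues of $\ad(Z_n+Y_n)$ are bounded on $\fg'$ and tend to infinity on $W$, and similarly for $G''$. Hence $g_n\cdot\fg''=\fg'$ for large $n$. Since $G'$ has finite index in its normaliser, projecting the hypothesis to $\fz'$ gives (1).

In case (2), we may pass to a subsequence on which $g_n$ acts on $\fz'$ as a fixed automorphism of finite order. By (1), the mean of the orbit of $Z_n$ under this automorphism is at bounded distance from $Z_n$. For large $n$, its centraliser is therefore $G'$; and it is fixed by $g_n$.
\end{proof}

\section{Compact, open subgroups}\label{sec:groups}

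We fix a twisted Levi subgroup $G'$ until the end of \S\ref{sec:hecke}. The letter $Z$ denotes an element of $\fz'$ with $m(Z)>0$.

\subsection{Norms}\label{sec:norms}

Let $A$ be a maximal split torus in $G'$, and $M=\Cent_{G'}(A)$. Define $\nu\colon M\to X_*(A)\otimes\mathbb R$ in the usual way, so that $|\lambda(a)|=q^{-\langle\lambda,\nu(a)\rangle}$ for $a\in A$ and $\lambda\in X^*(A)$. Let $x$ be a special point in the apartment of $A$ in the enlarged building of $G'$, and $K_0$ its stabiliser. Then $\ker\nu\subseteq K_0$ and $G'=K_0MK_0$ \cite[\S3.3]{tits}.

Let $E/k$ be a finite Galois extension splitting $G'$. By \cite[\S2.6]{tits}, the building of $G'$ embeds equivariantly in that of $G'_E$, hence in that of $G_E$, and the apartment of $A$ is mapped affinely into that of a split maximal torus of $G'_E$ containing $A$. The Moy--Prasad filtration of $\fg\otimes E$ at $x$ defines a norm $|\cdot|$ with the following properties.
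\begin{itemize}
\item It is $K_0$-invariant, and $|[X,Y]|\le|X|\,|Y|$.
\item The weight spaces of that maximal torus are orthogonal.
\item $|m\cdot X|=q^{-\langle\lambda,\nu(m)\rangle}|X|$ if $m\in M$ and $X$ has $A$-weight $\lambda$.
\end{itemize}
The last holds because $m$ moves $x$ by a translation of the apartment. We never need to compare this norm with the Moy--Prasad filtration over $k$.

\begin{notn}
Write $W=\bigoplus_tW_t$, where the eigenvalues of $\ad Z$ on $W_t$ have absolute value $t$. Each $W_t$ is $G'$-stable, and only finitely many such decompositions occur as $Z$ varies. Put
\[
\|w\|=\|w\|_Z=\max_t t^{1/2}|w_t|,\qquad \omega(w,w')=\omega_Z(w,w')=B(Z,[w,w']),
\]
and $\epsilon=m(Z)^{-1/2}$. For a subspace $V$ of $W$, let $V(\eta)$ be its closed ball of radius $\eta$ for $\|\cdot\|$. For a subspace of $\fg'$, we use the same notation for balls for $|\cdot|$. The dual of a lattice $L$ with respect to $\psi\circ\omega$ is $L^\vee$.
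\end{notn}

The form $\omega$ is symplectic and $G'$-invariant, and $L^\perp=[L^\vee,Z]$. Thus, if $V\subseteq W$ is a non-degenerate, $\ad Z$-stable subspace, and $L\subseteq L^\vee$ are dual lattices in $V$, then
\begin{equation}\label{eq:volume}
\meas(L)\,[L^\vee:L]^{1/2}=|\det(\ad Z|_V)|^{-1/2}.
\end{equation}

Lemma \ref{lem:est} says that $\fg$ is close to the semi-direct product of $\fg'$ with a Heisenberg algebra when $\epsilon$ is small.

\begin{lem}\label{lem:est}
There is a constant $C$ such that the following hold for $Y\in\fg'$ and $w,w'\in W$.
\begin{enumerate}
\item $|w|\le\epsilon\|w\|$ and $\|[Y,w]\|\le|Y|\,\|w\|$. The operator norm for $\|\cdot\|$ of a linear combination of elements of $G'$ is at most its operator norm for $|\cdot|$.
\item $|[w,w']_{\fg'}|\le\epsilon^2\|w\|\,\|w'\|$ and $\|[w,w']_W\|\le\epsilon\|w\|\,\|w'\|$.
\item $|\omega(w,w')|\le C\|w\|\,\|w'\|$ and $W(\eta)^\vee\subseteq W(C/\eta)$.
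\end{enumerate}
\end{lem}

\begin{proof}
Part (1) and the first half of (2) are immediate. If $w\in W_s$ and $w'\in W_t$ with $s\le t$, then $[w,w']_W$ has components only in those $W_u$ with $u\le t$. Its norm is thus at most $t^{1/2}|w|\,|w'|\le\epsilon\|w\|\,\|w'\|$. For (3), the $W_t$ are mutually orthogonal and non-degenerate for $B$, and $\ad Z$ multiplies $|\cdot|$ by $t$ on $W_t$.
\end{proof}

\subsection{Weil representations}

Let $(\Omega,S)$ be the smooth, irreducible Heisenberg representation of $(W,\omega)$, so that $\Omega(w)\Omega(w')=\psi(\omega(w,w')/2)\Omega(w+w')$. Suppose that $L\subseteq W$ is a lattice with $\psi(\omega(L,L)/2)=1$, and put $P_L=\avg_{l\in L}\Omega(l)$. Its image $S^L$ has dimension $[L^\vee:L]^{1/2}$, the operators $\Omega(w)P_L$ with $w\in L^\vee$ span $\End(S^L)$, and
\begin{equation}\label{eq:svn}
\tr(\Omega(w)P_L)=0\quad\text{for $w\in W\smallsetminus L$.}
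\end{equation}

The group $G'$ commutes with $\ad Z$, which is semisimple, invertible, and skew for $\omega$. It therefore acts on $W$ through a product of general linear and unitary groups over extensions of $k$. The metaplectic extension by the circle splits over such groups (\cite[Chapter 3]{mvw}, \cite{kudla}). So there is a smooth, unitary representation of $G'$ on $S$, again denoted by $\Omega=\Omega_Z$, with $\Omega(g)\Omega(w)\Omega(g)^{-1}=\Omega(g\cdot w)$. It is unique up to a twist. Lemma \ref{lem:weil} makes the choices uniformly in $Z$.

For $\gamma\in G'$ semisimple, write $W=W^\gamma\oplus W_\gamma$ for the decomposition into the kernel and image of $\gamma-1$. Then $S$ is the tensor product of the Heisenberg representations of the summands, and $\Omega(\gamma)$ has the form $1\otimes\Omega_\gamma$.

\begin{lem}\label{lem:weil}
We may, and do, choose the $\Omega_Z$ so that the following hold.
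\begin{enumerate}
\item For each small $\eta$, there is $\delta>0$ such that $\exp\fg'(\delta)$ acts trivially on $S^{W(\eta)}$, for all $Z$.
\item For each semisimple $\gamma\in G'$, there is $\eta>0$ such that, for all $Z$, the number
\[
\WW_Z(\gamma)=\tr(\Omega_\gamma P_L)
\]
is independent of the choice of lattice $L\subseteq W_\gamma(\eta)$ in $W_\gamma$.
\end{enumerate}
\end{lem}

\begin{proof}
For a single $Z$, (1) follows from smoothness. For (2), by \cite{howe:weil}, we have $\Omega_\gamma=c\int_{W_\gamma}\psi(Q(w))\Omega(w)\,dw$ for a constant $c$ and a quadratic form $Q$, where $dw$ is self-dual for $\psi\circ\omega$. By \eqref{eq:svn}, the trace is $c\avg_{w\in L}\psi(Q(w))$, which is $c$ for small $L$.

It remains to reduce to finitely many $Z$. Multiply each $W_t$ by a scalar of absolute value comparable to $t^{-1/2}$. This pulls $\|\cdot\|_Z$ back to a norm uniformly equivalent to $|\cdot|$, and $\omega_Z$ back to a form in a fixed compact set of $G'$-invariant symplectic forms. Two nearby such forms differ by a self-adjoint, $G'$-equivariant operator close to $1$, whose square root is an isometry between them. Thus each $(W,\omega_Z)$ is $G'$-equivariantly isometric to one of a finite list, by a map that distorts $\|\cdot\|$ by a bounded factor. Choose $\Omega$ for the members of the list, and transport it.
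\end{proof}

The number $\WW_Z(\gamma)$ is the value at $\gamma$ of a Weil character of $W_\gamma$. Its absolute value is $|\det(1-\gamma|_{W_\gamma})|^{-1/2}$ \cite{howe:weil}, and its argument is expressed in terms of a Weil index and the chosen splitting in \cite{thomas}. It takes the place of the Gauss sums in \cite{spice1}.

\subsection{Types}

Fix a small $\delta_0$, so that $\exp\fg'(\delta_0)$ is a subgroup of $K_0$. We say that a character $\chi$ of $G'$ is \emph{attached to $Z$} if $\chi\circ\exp=\psi_Z$ on $\fg'(\delta_0)$. Such a character exists for every $Z$. Indeed, $\psi_Z\circ\log$ factors through an open subgroup of the group of rational points of the torus $G'/G'_{\mathrm{der}}$.

\begin{defn}\label{defn:level}
Given $\eta>0$ and $0<\delta\le\delta_0$, put
\[
\fk=\fg'(\delta),\qquad L=W(\eta),\qquad\fj=\fk\oplus L,\qquad\fj^\vee=\fk\oplus L^\vee.
\]
We call $\ell=(\eta,\delta)$ a \emph{level} if, for all sufficiently generic $Z$,
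\begin{itemize}
\item $\psi$ is trivial on $p^{-1}\omega(L,L)$,
\item $[\fj^\vee,\fj^\vee]\subseteq p^2\fj$, and
\item $\exp\fk$ acts trivially on $S^L$.
\end{itemize}
One level is \emph{deeper} than another if both its entries are smaller.
\end{defn}

By Lemmas \ref{lem:est} and \ref{lem:weil}, the pair $(\eta,\delta)$ is a level whenever $\eta$ is small, and $\delta$ is small in terms of $\eta$. Fix a level, and let $Z$ be sufficiently generic. Then $K=\exp\fk$, $J=\exp\fj$, and $J^\vee=\exp\fj^\vee$ are groups, and $K$ does not depend on $Z$. Since $B(Z,[\fg',\fg])=0$, the BCH formula shows that $\theta=\psi_Z\circ\log$ is a character of $J$. The pair $(J,\theta)$ is normalised by $K_0$. It is also normalised by $\exp w$ for $w\in L^\vee$, since $(\exp(w)-1)\cdot\fj\subseteq[w,\fj]\subseteq\ker\psi_Z$. We call it \emph{the type of $(G',\ell,Z)$}, and put
\[
e=e_{J,\theta},\qquad e'=e_{K,\theta},\qquad P=P_L.
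\]
The product map $K\times\exp L\to J$ is a measure-preserving bijection, so
\begin{equation}\label{eq:e}
e=\avg_{\kappa\in K,\ l\in L}\theta(\kappa)^{-1}\kappa\exp(l).
\end{equation}

Lemma \ref{lem:intertwine} allows us to apply Lemma \ref{lem:conj} to intertwining types.

\begin{lem}\label{lem:intertwine}
Let $(J'',\theta'')$ be the type of another triple $(G'',\ell'',Z'')$, with idempotent $e''$. If $ege''\ne0$, then some element of $J^\vee gJ''^\vee$ carries a point of $Z''+\fk''^\perp$ into $Z+\fk^\perp$. There is such a $g$ whenever an irreducible representation contains both types.
\end{lem}

\begin{proof}
The characters $\psi_Z$ and $\psi_{g\cdot Z''}$ agree on $\fj\cap g\cdot\fj''$, so $Z+\fj^\perp$ meets $g\cdot(Z''+\fj''^\perp)$. We have $\fj^\perp=\fk^\perp\oplus[L^\vee,Z]$, and $[L^\vee,\fj^\perp]\subseteq p^2\fj^\perp$ by duality. Lemma \ref{lem:hensel} thus gives $Z+\fj^\perp=\exp(L^\vee)\cdot(Z+\fk^\perp)$, and likewise for $Z''$. The last claim holds because the translates of any non-zero vector span an irreducible representation.
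\end{proof}

The non-zero weights of $A$ on $\fg$ cut $X_*(A)\otimes\mathbb R$ into finitely many closed chambers $c$. By Gordan's lemma, the monoid $M_c=\nu^{-1}(c)$ is generated by $\ker\nu$ and finitely many other elements. A chamber determines a decomposition $\fg=\fg_+\oplus\fg_0\oplus\fg_-$, which is respected by $\fk$, $L$, and $L^\vee$. The groups $K$, $J$, and $J^\vee$ have corresponding Iwahori decompositions $J=J_+J_0J_-$, and so on, since the product map is a small perturbation of the identity. The character $\theta$ is trivial on $J_\pm$. For $m\in M_c$, the properties of the norm show that $m$ contracts the `$+$' parts, $m^{-1}$ contracts the `$-$' parts, and $m$ preserves the `$0$' parts. It follows in the usual way that, for $m_1,m_2\in M_c$,
\begin{equation}\label{eq:positive}
\begin{gathered}
em_1em_2e=em_1m_2e,\qquad e'm_1e'm_2e'=e'm_1m_2e',\\
P\Omega(m_1)P\Omega(m_2)P=P\Omega(m_1m_2)P.
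\end{gathered}
\end{equation}

Lemma \ref{lem:support} describes the support of $e\HH(G)e$.

\begin{lem}\label{lem:support}
If $Z$ is sufficiently generic, then
\begin{enumerate}
\item for $g\in G$, we have $ege\ne0$ if and only if $g\in J^\vee G'J^\vee$; and
\item for $g\in G'$, we have $J^\vee gJ^\vee\cap G'=KgK$ and $P\Omega(g)P\ne0$.
\end{enumerate}
\end{lem}

\begin{proof}
The `only if' in (1) follows from Lemmas \ref{lem:intertwine} and \ref{lem:conj}(2). For the `if', an element $g\in G'$ fixes $Z$, so $\theta$ agrees with its conjugate on $J\cap gJg^{-1}=\exp(\fj\cap g\cdot\fj)$.

For the first part of (2), we may assume that $g\in M_c$ for some $c$, since $K_0$ normalises $K$ and $J^\vee$. Then $J^\vee gJ^\vee=J_+^\vee\,(gJ_0^\vee)\,J_-^\vee$ lies in the big cell attached to $c$. The factorisation of an element of the big cell is unique, and is respected by the connected centre of $G'$. So, if the element lies in $G'$, then so do its three factors. Finally, $J^\vee\cap G'=K$, because a small $X$ commutes with $Z$ if $\exp X$ fixes $Z$. For the second part, \eqref{eq:svn} gives
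\[
\tr\bigl(P\Omega(g)P\Omega(g)^{-1}\bigr)=\avg_{l\in g\cdot L}\tr(P\Omega(l))>0.\qedhere
\]
\end{proof}

\section{Hecke-algebra isomorphisms}\label{sec:hecke}

\subsection{Relations of bounded length}

We keep the level $\ell$. In the tensor product of the distribution algebra of $G'$ with $\End(S)$, put
\[
\ul g=g\otimes\Omega(g)\quad(g\in G'),\qquad\ul w=1\otimes\Omega(w)\quad(w\in W),\qquad\ul e=e'\otimes P.
\]
A \emph{word} in letters $g\in G'$, $w\in W$, and $e$ has two values. Its \emph{model value} is the product of the underlined letters. Its \emph{true value} is the product of the distributions $g$, $\exp w$, and $e$ on $G$. Lemma \ref{lem:words} is our precise version of the assertion that $G$ is close to a semi-direct product.

\begin{lem}\label{lem:words}
Fix a finite set $\Gamma\subseteq G'$ and an integer $N$. Consider the words of length at most $N$ that end in $e$ and have letters in $\Gamma\cup L^\vee\cup\{e\}$. If $Z$ is sufficiently generic, then every linear relation among their model values holds among their true values.
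\end{lem}

\begin{proof}
Fix $R>0$. For $w,w'\in W(R)$, the BCH formula gives
\[
\exp(-w-w')\exp(w)\exp(w')=\exp\bigl(\tfrac12[w,w']+U\bigr),
\]
where $U$ is a sum of terms of degree at least $3$. By Lemma \ref{lem:est}, as $\epsilon\to0$, the components of $[w,w']$ and $U$ tend to $0$ in the norms $|\cdot|$ on $\fg'$ and $\|\cdot\|$ on $W$. So does $B(Z,U)$, each of its terms being the $\omega$-pairing of $w$ or $w'$ with the $W$-component of a bracket. Thus, for sufficiently generic $Z$,
\begin{equation}\label{eq:heis}
\exp(w)\exp(w')e=\psi(\omega(w,w')/2)\exp(w+w')e.
\end{equation}
We also have $\exp(w)g=g\exp(g^{-1}\cdot w)$ for $g\in G'$, and $\kappa e=\theta(\kappa)e$ for $\kappa\in K$. These three rules, and \eqref{eq:e}, hold for model values too.

Use \eqref{eq:e} to expand each $e$ in a word other than the last. Then move all elements of $G'$ to the left, and combine the elements of $W$, starting from the right. By Lemma \ref{lem:est}, all the elements of $W$ that occur lie in $W(R)$, for an $R$ depending only on $\Gamma$, $N$, and $\ell$. The word becomes an average of multiples of words $gwe$. By the same rules, we can put $g$ in a fixed set of representatives for $G'/K$, and then $w$ in a fixed set of representatives for $W(R)/L$. This expresses the model value and the true value as linear combinations of the values of these normal words, with the same coefficients. The model values $ge'\otimes\Omega(g)\Omega(w)P$ of the normal words are linearly independent, by \eqref{eq:svn}. The result follows.
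\end{proof}

\subsection{The isomorphism}

Put $\HH'=e'\HH(G')e'$ and $\EE=\End(S^L)$. Theorem \ref{thm:hecke} is our first main result. Note that its formula holds for all $g\in G'$, although Lemma \ref{lem:words} sees only a bounded part of $G'$.

\begin{thm}\label{thm:hecke}
If $Z$ is sufficiently generic, in terms of $G'$ and $\ell$, then there is a unique algebra isomorphism
\[
\Phi\colon\HH'\otimes\EE\longrightarrow e\HH(G)e
\]
such that $\Phi(e'ge'\otimes P\Omega(g)P)=ege$ for all $g\in G'$, and $\Phi(e'\otimes\Omega(w)P)=\exp(w)e$ for all $w\in L^\vee$. It carries $e'ge'\otimes\EE$ onto the space of elements supported in $J^\vee gJ^\vee$.
\end{thm}

\begin{proof}
The Hecke algebra of $(G',K)$ is a finite module over its centre, which is a finitely generated algebra \cite[Corollaire 3.4]{bernstein}. It is therefore finitely presented. Twisting by a character attached to $Z$ identifies it with $\HH'$. So $\HH'$ has a presentation with generators $t_g=e'ge'$, for $g$ in a finite set $\Gamma$, and relations of bounded degree, where $\Gamma$ and the bound do not depend on $Z$. We may, and do, assume that $\Gamma$ contains representatives for $K_0/K$, and generators modulo $\ker\nu$ for each $M_c$.

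The algebra $\HH'\otimes\EE$ is then presented by the generators $t_g\otimes P$ and $\ul w\,\ul e$, with $g\in\Gamma$ and $w\in L^\vee$, and three kinds of relations: those of $\HH'$; the linear and quadratic relations that hold in $\EE$; and commutativity of the two kinds of generators. Since $\EE$ is simple and $P\Omega(g)P\ne0$, we can write $t_g\otimes P$ as a combination of the model values $\ul w\,\ul e\,\ul g\,\ul w'\,\ul e$ with $w,w'\in L^\vee$. Send it to the same combination of true values, and send $\ul w\,\ul e$ to $\exp(w)e$. Each defining relation becomes a linear relation among words of bounded length. By Lemma \ref{lem:words}, we obtain a homomorphism $\Phi$. The identity $\ul e\,\ul g\,\ul e=(t_g\otimes P)(e'\otimes P\Omega(g)P)$ is another such relation, so
\begin{equation}\label{eq:phi}
\Phi(\ul e\,\ul g\,\ul e)=ege
\end{equation}
for $g\in\Gamma$. Now $K_0$ commutes with $e$ and $\ul e$, and $G'=\bigcup_cK_0M_cK_0$. So \eqref{eq:positive} extends \eqref{eq:phi} to all $g\in G'$.

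By Lemma \ref{lem:support}(1), the elements $\exp(w)\,ege\,\exp(w')$, with $g\in G'$ and $w,w'\in L^\vee$, span $e\HH(G)e$. Thus $\Phi$ is surjective. Its source is the direct sum, over $g\in K\backslash G'/K$, of the simple $\EE$-bimodules $e'ge'\otimes\EE$. By Lemma \ref{lem:support}, each of these is generated by $\ul e\,\ul g\,\ul e$, and has non-zero image supported in $J^\vee gJ^\vee$; and these supports are disjoint. This gives injectivity, uniqueness, and the last claim.
\end{proof}

\begin{defn}
Let $\pi'$ be an irreducible representation of $G'$ with $e'\pi'\ne0$. Equivalently, $\pi'=\sigma\otimes\chi$, where $\sigma^K\ne0$ and $\chi$ is attached to $Z$. We write $\pi_Z(\pi')$ for the irreducible representation $\pi$ of $G$ such that $e\pi$ corresponds under $\Phi$ to $e'\pi'\otimes S^L$.
\end{defn}

The map $\pi_Z$ is a bijection onto the set of irreducible representations containing $(J,\theta)$. For $g\in G'$ and $w\in L^\vee$, we have
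\begin{equation}\label{eq:trace}
\tr\pi(g\exp(w)e)=\tr\pi'(ge')\cdot\tr\bigl(\Omega(g)\Omega(w)P\bigr).
\end{equation}

\begin{rem}\label{rem:level}
Suppose that $Z$ is also sufficiently generic for a deeper level, whose associated objects we mark with a subscript $1$. Multiplying \eqref{eq:e} by $e_1$, and its model by $\ul e_1$, shows that $\Phi_1(\ul e)=e$. Then $\Phi_1$ restricts to $\Phi$, by uniqueness. So $\pi_Z(\pi')$ does not change when we pass to the deeper level.
\end{rem}

\begin{cor}\label{cor:cusp}
The representation $\pi=\pi_Z(\pi')$ is supercuspidal if and only if $\pi'$ is supercuspidal and the centre of $G'$ is compact modulo that of $G$.
\end{cor}

\begin{proof}
The representation $\pi$ is supercuspidal exactly when $g\mapsto\pi(ege)$ has compact support modulo the centre of $G$. That support is $J^\vee\Sigma J^\vee$, where $\Sigma$ is the support of $g\mapsto\pi'(e'ge')$; and $\Sigma$ is stable under the centre of $G'$.
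\end{proof}

\section{Sampling and exhaustion}\label{sec:exist}

\subsection{A uniform version of Howe's argument}

In this subsection, $H$ is any connected, reductive $k$-group. We show that an invariant distribution that is visible at a given resolution is already visible, at a slightly finer resolution, close to a Cartan subalgebra. It is easiest to argue with sequences.

\begin{lem}\label{lem:howe}
Let $L\subseteq\fh$ be a lattice, and $(T_n)$ a sequence of invariant distributions on $\fh$, each giving non-zero mass to some coset of $L$. After passing to a subsequence, there are a Cartan subalgebra $\ft$, a lattice $L_1$, and elements $X_n$ at bounded distance from $\ft$, such that $T_n(X_n+L_1)\ne0$.
\end{lem}

\begin{proof}
We use induction on $\dim H$, and pass to subsequences without comment. The hypothesis is preserved when $L$ shrinks, so we may assume that $L$ is a ball for the norm of \S\ref{sec:norms}, constructed with $G'=G=H$. By the Iwasawa decomposition, every parabolic subgroup of $H$ is then defined by a cocharacter for which $L$ is graded.

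Among the $X_n$ with $T_n(X_n+L)\ne0$, choose one whose component $Y_n$ in $[\fh,\fh]$ minimises $\max(1,|Y_n|)$. If $(Y_n)$ is bounded, then any $\ft$ will do. Otherwise, there are scalars $t_n\to0$ such that $t_nY_n$ tends to some $Y\ne0$.

We claim that $Y$ is not nilpotent. If it is, then the nilradical $\fn$ of its Jacobson--Morozov parabolic subalgebra satisfies $Y\in\fn\subseteq[\fh,Y]$. A suitable value $a$ of a cocharacter as above satisfies $|a\cdot Y|<|Y|$ and $a^{-1}\cdot L\subseteq L+\fn$. Each class in the finite group $(L+a^{-1}\cdot L)/L$ thus has a representative $[u,Y]$. For large $n$, the element $\exp(t_nu)$ preserves $L$, and carries $X_n$ into $X_n+[u,Y]+L$. So $T_n$ gives the same non-zero mass to all the cosets of $L$ in $X_n+L+a^{-1}\cdot L$. Conjugating by $a$, we find that
\[
T_n(a\cdot X_n+a\cdot L+L)\ne0.
\]
Some coset of $L$ at bounded distance from $a\cdot X_n$ therefore has non-zero mass. For large $n$, this contradicts the choice of $X_n$.

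Thus the centraliser $H'$ of the semisimple part of $Y$ is a proper, twisted Levi subgroup of $H$, and $Y\in\fh'_{\mathrm{reg}}$. Write $\fh=\fh'\oplus V$. Shrinking $L$, and moving $X_n$ by a bounded amount, we may assume that $L=L'\oplus L_V$. Since $H\times\fh'\to\fh$ is submersive at $(1,Y)$, we may also assume, after conjugating by elements that tend to $1$, that $X_n\in\fh'$. Then $(\ad X|_V)^{-1}=O(|t_n|)$ for $X\in X_n+L'$. By Remark \ref{rem:hensel}, we have $T_n|_{\fh'}(X_n+L')\ne0$.

Let $U_n$ be the set of $X\in\fh'$ such that all eigenvalues of $\ad X$ on $V$ have absolute value at least $|t_n|^{-1/2}$. It is open, closed, and $H'$-invariant, and it contains $X_n+L'$ for large $n$. Apply the inductive hypothesis to the product of $T_n|_{\fh'}$ with the characteristic function of $U_n$. We obtain a Cartan subalgebra $\ft\subseteq\fh'$, a lattice $L_1'$, and cosets $X'_n+L_1'$ of non-zero mass, at bounded distance from elements $D_n\in\ft$. A bounded perturbation of a diagonal matrix does not change the absolute values of its large eigenvalues, as one sees from the Newton polygon. Since $X'_n+L'_1$ meets $U_n$, it follows for large $n$ that $D_n\in U_n$, and then that $X'_n+L'_1\subseteq U_n$. Hence $T_n|_{\fh'}(X'_n+L_1')\ne0$ and $(\ad X'_n|_V)^{-1}\to0$. By Remark \ref{rem:hensel} again, $T_n(X'_n+(L_1'\oplus L_V))\ne0$.
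\end{proof}

\begin{prop}\label{prop:howe}
There are a finite set $\mathcal T$ of Cartan subalgebras of $\fh$, and lattices $L_0$, $L_1$, $L_2$, with the following property. If $t\in k^\times$, and an invariant distribution $T$ gives non-zero mass to a coset of $tL_0$, then $T(X+tL_1)\ne0$ for some $\ft\in\mathcal T$ and $X\in\ft+tL_2$.
\end{prop}

\begin{proof}
By dilation, we may assume that $t=1$. Let $\mathcal T$ represent the conjugacy classes of Cartan subalgebras, and let $L_0$ be arbitrary. If the choice $(L_1,L_2)=(p^nL_0,p^{-n}L_0)$ admitted a counterexample $T_n$ for every $n$, then the sequence $(T_n)$ would contradict Lemma \ref{lem:howe}.
\end{proof}

\subsection{Sampling characters}

Let $\gamma\in G$ be semisimple, and put $H=\Cent_G(\gamma)^\circ$. For a twisted Levi subgroup $G'$ containing $\gamma$, put $H'=\Cent_{G'}(\gamma)^\circ$. This is the centraliser of $\fz'$ in $H$, so it equals $H\cap G'$ and is a twisted Levi subgroup of $H$. We have $\fh=\fh'\oplus W^\gamma$. We use the same conventions with double primes.

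Lemma \ref{lem:suffice} identifies the sample values that we need to compute.

\begin{lem}\label{lem:suffice}
There is a finite set $\mathcal L$ of twisted Levi subgroups of $G$ containing $\gamma$, with the following property. Choose a lattice $\Lambda''\subseteq\fh''$ for each $G''\in\mathcal L$. Then there is a lattice $\VV\subseteq\fh$ such that, if $(T_n)$ is a sequence of invariant distributions on $\fh$ and no $\hat T_n$ vanishes on $\VV$, then, after passing to a subsequence,
\[
T_n|_{\fh''}(X_n+\Lambda''^\perp)\ne0
\]
for some $G''\in\mathcal L$, and some $X_n\in\fh''$ at bounded distance from an increasingly generic sequence $(Z''_n)$ for $G''$.
\end{lem}

\begin{proof}
We use the notation of Proposition \ref{prop:howe}. Each $\ft\in\mathcal T$ is the Lie algebra of a maximal torus of $G$ containing $\gamma$. Let $\mathcal L$ consist of the twisted Levi subgroups containing one of these tori. For each $G''\in\mathcal L$, choose a lattice $L''\subseteq\fh$ that is the sum of $\Lambda''^\perp$ and a lattice in $W''^\gamma$. Choose $t$ so that $tL_1$ contains every $L''$, and put $\VV=(tL_0)^\perp$.

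By \eqref{eq:fourier} and Proposition \ref{prop:howe}, along a subsequence $T_n$ gives non-zero mass to a coset of $tL_1$ at bounded distance from an element $D_n$ of a fixed $\ft\in\mathcal T$. We may assume that, for each root $\alpha$ of $\ft$ in $\fg$, the sequence $|\alpha(D_n)|$ either is bounded or tends to infinity. The roots of the first kind form a Galois-stable set that contains every root in its span. They are therefore the roots of some $G''\in\mathcal L$. The projection $Z''_n$ of $D_n$ to $\fz''$ is at bounded distance from $D_n$, and is increasingly generic. Now some coset of $L''$ at bounded distance from $Z''_n$ has non-zero mass. By Remark \ref{rem:hensel}, applied at $Z''_n$ with a large lattice, we may conjugate this coset so that it has a representative $X_n\in\fh''$. Now apply that remark at $X_n$, with the lattice $L''$.
\end{proof}

Proposition \ref{prop:sample} compares sample values on $G$ with sample values on $G'$. It is where the Weil character appears. In its statement, the condition on $\Lambda$ does not depend on $\mathcal B$; this is what makes the neighbourhood in Theorem \ref{thm:char} uniform.

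\begin{prop}\label{prop:sample}
Let $G'$ be a twisted Levi subgroup containing $\gamma$, and let $\Lambda$ be a sufficiently small dilate of a given lattice in $\fh'$. Let $\mathcal B\subseteq\fh'$ be bounded. If $\ell_1$ is a sufficiently deep level, and then $Z$ is sufficiently generic, the following hold for all $X\in Z+\mathcal B$ and all irreducible representations $\pi$ of $G$.
\begin{enumerate}
\item We have $T_{\pi,\gamma}|_{\fh'}(X+\Lambda^\perp)=0$ unless $\pi$ contains the type of $(G',\ell_1,Z)$.
\item If $\pi$ contains that type, say $\pi=\pi_Z(\pi')$, then $T_{\pi,\gamma}|_{\fh'}(X+\Lambda^\perp)$ equals
\[
|\det(\ad Z|_{W^\gamma})|^{-1/2}\,\WW_Z(\gamma)\avg_{Y\in\Lambda}\Theta_{\pi'}(\gamma\exp Y)\psi_{-X}(Y).
\]
\end{enumerate}
\end{prop}

\begin{proof}
Put $\fq'=(\gamma-1)\fg'$ and $\fq=\fq'\oplus W_\gamma$. We choose, in this order, $\eta$ small; $\Lambda$ small; $\delta$ so small that $\fh'(\delta)\subseteq\Lambda$ and $\psi(B(\mathcal B,\fg'(\delta)))=1$; and $Z$ generic. Put
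\[
L=W^\gamma(\eta)\oplus W_\gamma(\eta),\qquad\fb=\fh'(\delta)\oplus\fq'(\delta)\oplus L,\qquad\fa=\Lambda+\fb.
\]
By Lemma \ref{lem:est}(1), the lattice $\fb$ contains a fixed multiple of $\fg'(\delta)\oplus W(\eta)$, and there is an integer $c\ge0$, depending only on $\gamma$, such that $(\gamma^{\pm1}-1)^{-1}$ carries $\fq\cap\fb$ into $p^{-c}\fb$. Put $N=2c+2$. By Lemma \ref{lem:est}, our choices can be made so that
\[
[\fa,\fa]\subseteq p^N\fa,\qquad[\fa,\fb]\subseteq p^N\fb,\qquad\psi_Z(p^{-N}[\fa,\fb])=1.
\]
Since $\psi_X=\psi_Z$ on $\fb$, we obtain the following.
\begin{itemize}
\item[($*$)] Consider a BCH term of degree $n\ge2$ in elements of $p^{-c}\fa$, at least one of which lies in $p^{-c}\fb$. It lies in $p^{1-n-cn+N(n-2)}[\fa,\fb]$, hence in $p^{n-1}\fb$ and in the kernel of $\psi_X$.
\end{itemize}
We also arrange that $\eta$ is as in Lemma \ref{lem:weil}(2), and that $\exp(\fa\cap\fg')$ acts trivially on $S^L$.

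We first express the sample value as an integral over $\fh$. Let $\fu=W^\gamma(\eta)^\vee$, the dual being taken in $W^\gamma$. For generic $Z$, we have $[\fu,X]=[\fu,Z]=W^\gamma(\eta)^\perp$. For small $\Lambda$ and generic $Z$, we have $[\fu,\fa\cap\fh]\subseteq p^2(\fa\cap\fh)$. By duality, Lemma \ref{lem:hensel} applies in $H$. With \eqref{eq:fourier}, it gives
\begin{equation}\label{eq:s1}
T_{\pi,\gamma}|_{\fh'}(X+\Lambda^\perp)=\meas(W^\gamma(\eta))\avg_{Y\in\fa\cap\fh}\Theta_\pi(\gamma\exp Y)\psi_{-X}(Y).
\end{equation}

Next we pass from $\fh$ to $\fg$. For $Y\in\fa\cap\fh$ and $v\in\fa\cap\fq=\fb\cap\fq$, put $u=(\gamma^{-1}-1)^{-1}v$ and
\[
U=\log\bigl(\exp(\gamma^{-1}\cdot u)\exp(Y)\exp(-u)\bigr).
\]
Then $\gamma\exp U$ is conjugate to $\gamma\exp Y$. By ($*$), the map $Y+v\mapsto U$ is a small perturbation of the identity of $\fa$, and $\psi_X(U)=\psi_X(Y+v)=\psi_X(Y)$. Thus
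\begin{equation}\label{eq:s2}
\avg_{Y\in\fa\cap\fh}\Theta_\pi(\gamma\exp Y)\psi_{-X}(Y)=\tr\pi(\gamma f),\quad\text{where }f=\avg_{U\in\fa}\psi_{-X}(U)\exp(U).
\end{equation}
Let $\ell_1$ be so deep that $\fj_1\subseteq\fb$. By ($*$), we have $fe_1=f$. This proves (1).

By ($*$) once more,
\[
f=\avg_{Y\in\fa\cap\fg',\ w\in L}\psi_{-X}(Y)\exp(Y)\exp(w).
\]
Apply \eqref{eq:trace} at the level $\ell_1$. Since $\avg_{w\in L}\Omega(w)P_1=P_L$ and $\Omega(\exp Y)P_L=P_L$, we obtain
\[
\tr\pi(\gamma f)=\tr\pi'(\gamma f')\cdot\tr(\Omega(\gamma)P_L),
\]
where $f'=f'e_1'$ is the analogue of $f$ for $G'$. By \eqref{eq:s2} for $G'$, the first factor is the average appearing in (2). The second is $[\fu:W^\gamma(\eta)]^{1/2}\,\WW_Z(\gamma)$. Now (2) follows from \eqref{eq:s1} and \eqref{eq:volume}.
\end{proof}

\subsection{Exhaustion}\label{sec:exhaust}

Theorem \ref{thm:exhaust} is our second main result. We allow arbitrary genericity thresholds in its statement so that it can be combined with both Theorem \ref{thm:hecke} and Theorem \ref{thm:char}.

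\begin{thm}\label{thm:exhaust}
Suppose given a real number $m(G',\ell)$ for every twisted Levi subgroup $G'$ and level $\ell$. There is a finite set $\mathcal P$ of pairs $(G',\ell)$ with the following property. For every Bernstein block $\mathfrak s$ of $G$, there are
\begin{itemize}
\item a pair $(G',\ell)\in\mathcal P$,
\item an element $Z\in\fz'$ with $m(Z)\ge m(G',\ell)$, and a character $\chi$ attached to it, and
\item one of the finitely many blocks $\mathfrak s'$ of $G'$ that are generated by $K$-fixed vectors,
\end{itemize}
such that $\Phi$ induces an equivalence of categories from $\mathfrak s'\otimes\chi$ to $\mathfrak s$. In particular, every irreducible representation of $G$ has the form $\pi_Z(\sigma\otimes\chi)$ for such data.
\end{thm}

\begin{proof}
We may increase $m(G',\ell)$, and so assume that Theorem \ref{thm:hecke} applies whenever $m(Z)\ge m(G',\ell)$. An irreducible character does not vanish on any neighbourhood of $1$, since its mean value on a small compact, open subgroup is positive. Lemma \ref{lem:suffice} and Proposition \ref{prop:sample}(1), with $\gamma=1$, therefore give the following.
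\begin{itemize}
\item[($\dagger$)] Every sequence $(\pi_n)$ of irreducible representations has a subsequence along which $\pi_n$ contains the type of $(G',\ell,Z_n)$, with $G'$ and $\ell$ fixed and $(Z_n)$ increasingly generic.
\end{itemize}
We may modify this conclusion by conjugating $G'$ and the $Z_n$ by a fixed element, or by adding a bounded sequence in $\fz'$ to $(Z_n)$, at the cost of passing to a deeper, fixed level. Indeed, these operations change the norms by bounded factors, and a bounded change in $Z_n$ does not affect $\psi_{Z_n}$ on a small enough $\fk$.

Say that $(G',\ell,Z)$ \emph{serves} $\mathfrak s$ if $m(Z)\ge m(G',\ell)$ and every irreducible representation in $\mathfrak s$ contains its type. We claim that finitely many pairs $(G',\ell)$ suffice to serve all blocks. Choose representatives for the conjugacy classes of twisted Levi subgroups and, for each, a sequence of levels $\ell_j$ whose entries decrease to $0$. If the claim fails, then for each $n$ there is a block $\mathfrak s_n$ that is not served using any of these groups and any $\ell_j$ with $j\le n$. Choose an irreducible $\pi_n$ in $\mathfrak s_n$, and apply ($\dagger$), with $G'$ among our representatives. For each $j$, choose $n(j)\ge j$ in the resulting subsequence with $m(Z_{n(j)})\ge m(G',\ell_j)$. There is then an irreducible $\tilde\pi_j$ in $\mathfrak s_{n(j)}$ that does not contain the type of $(G',\ell_j,Z_{n(j)})$.

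By ($\dagger$), along a subsequence $\tilde\pi_j$ contains the type of some $(G'',\ell'',Z''_j)$. Now $\pi_{n(j)}$ and $\tilde\pi_j$ are subquotients of representations parabolically induced from unramified twists of one supercuspidal representation. The restriction of such an induced representation to a compact subgroup is independent of the twist, and for a generic twist the representation is irreducible \cite[\S VI.8.5]{renard}. So one irreducible representation contains the types of both $(G',\ell,Z_{n(j)})$ and $(G'',\ell'',Z''_j)$. By Lemmas \ref{lem:intertwine} and \ref{lem:conj}, along a subsequence there is a fixed $g$ such that $gG''g^{-1}=G'$ and $g\cdot Z''_j-Z_{n(j)}$ is bounded. Hence $\tilde\pi_j$ contains the type of $(G',\tilde\ell,Z_{n(j)})$ for a fixed level $\tilde\ell$. This is a contradiction once $\ell_j$ is deeper than $\tilde\ell$, and the claim follows.

If $(G',\ell,Z)$ serves $\mathfrak s$, then $V\mapsto eV$ identifies $\mathfrak s$ with the category of modules over an indecomposable direct factor of $e\HH(G)e$ \cite[\S3]{bk:types}. The group $K$ is normal in $K_0$ and has Iwahori decompositions. So the category of modules over the Hecke algebra of $(G',K)$ is the product of the finitely many blocks generated by $K$-fixed vectors \cite[Corollaire 3.9]{bernstein}. The result now follows from Theorem \ref{thm:hecke}.
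\end{proof}

\begin{cor}
There is a finite set of pairs $(G',\sigma)$, where $G'$ is a twisted Levi subgroup whose centre is compact modulo that of $G$ and $\sigma$ is an irreducible supercuspidal representation of $G'$, such that every irreducible supercuspidal representation of $G$ is $\pi_Z(\sigma\otimes\chi)$ for one of these pairs and some $Z$ and $\chi$.
\end{cor}

\begin{proof}
Combine Theorem \ref{thm:exhaust} with Corollary \ref{cor:cusp}, and absorb unramified twists of $\sigma$ into $\chi$.
\end{proof}

\section{Computation of asymptotic expansions}\label{sec:compute}

\subsection{The character formula}

Let $G'$ be a twisted Levi subgroup and $\ell$ a level. Let $\gamma\in G$ be any semisimple element, not necessarily compact and not necessarily in $G'$, and put $H=\Cent_G(\gamma)^\circ$. Write $\gamma_g=g\gamma g^{-1}$.

There are only finitely many double cosets $G'gH$ with $\gamma_g\in G'$. Indeed, $g\mapsto g^{-1}\cdot Z$ embeds them in the finite set of semisimple $H$-orbits in $\fh$ that lie in the $G$-orbit of $Z$. For such a $g$, and a nilpotent orbit $\OO'$ of $\Cent_{G'}(\gamma_g)^\circ$, the set $Hg^{-1}\cdot(Z+\OO')$ is a single $H$-orbit in $\fh$.

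Theorem \ref{thm:char} is our third main result. It is the counterpart of the main theorem of \cite{spice1}.

\begin{thm}\label{thm:char}
There is a neighbourhood $\VV$ of $0$ in $\fh$, depending only on $G'$, $\ell$, and $\gamma$, with the following property. Suppose that
\begin{itemize}
\item $Z\in\fz'$ is sufficiently generic, in terms of $G'$, $\ell$, and $\gamma$,
\item $\chi$ is a character of $G'$ attached to $Z$, and
\item $\sigma$ is an irreducible representation of $G'$ with $\sigma^K\ne0$.
\end{itemize}
Put $\pi=\pi_Z(\sigma\otimes\chi)$. Then, for all regular, semisimple $Y\in H\cdot\VV$,
\begin{equation}\label{eq:main}
\Theta_\pi(\gamma\exp Y)=\sum_{\substack{g\in G'\backslash G/H\\\gamma_g\in G'}}\WW_Z(\gamma_g)\,\chi(\gamma_g)\sum_{\OO'}c_{\OO'}(\sigma,\gamma_g)\,\hat\mu_{Hg^{-1}\cdot(Z+\OO')}(Y),
\end{equation}
where $\OO'$ runs over the nilpotent orbits of $\Cent_{G'}(\gamma_g)^\circ$.
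\end{thm}

\begin{proof}
Let $\mathcal L$ be as in Lemma \ref{lem:suffice}. For each $G''\in\mathcal L$, choose representatives for the finitely many cosets $G'g$ with $gG''g^{-1}=G'$. Choose $\Lambda''\subseteq\fh''$ so small that Proposition \ref{prop:sample} applies to $(G'',\gamma,\Lambda'')$ and, for each representative $g$,
\begin{itemize}
\item Proposition \ref{prop:sample} applies to $(G',\gamma_g,g\cdot\Lambda'')$,
\item $g\cdot\Lambda''\subseteq\fg'(\delta_0)$, and
\item the local character expansion of every $\sigma$ about $\gamma_g$ is valid on $g\cdot\Lambda''$.
\end{itemize}
The last is possible by Lemma \ref{lem:lce}. Let $\VV$ be the lattice that Lemma \ref{lem:suffice} provides. Its proof allows us to take $\VV$ as small as we like.

Suppose that the theorem fails. Then there are an increasingly generic sequence $(Z_n)$, and corresponding $\chi_n$, $\sigma_n$, and $\pi_n$, for which the two sides of \eqref{eq:main} differ on $\VV$. They are the Fourier transforms of $T_n=T_{\pi_n,\gamma}$ and of a combination $R_n$ of orbital measures. By Lemma \ref{lem:suffice}, along a subsequence,
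\begin{equation}\label{eq:differ}
T_n|_{\fh''}(X_n+\Lambda''^\perp)\ne R_n|_{\fh''}(X_n+\Lambda''^\perp),
\end{equation}
where $X_n\in\fh''$ is at bounded distance from an increasingly generic sequence $(Z''_n)$ for some $G''\in\mathcal L$. We may assume that one side is non-zero for all $n$.

If it is the left-hand side, then Proposition \ref{prop:sample}(1) shows that $\pi_n$ contains the type of $(G'',\ell'',Z''_n)$ for a fixed $\ell''$. It also contains the type of $(G',\ell,Z_n)$. By Lemma \ref{lem:intertwine}, the hypothesis of Lemma \ref{lem:conj} is satisfied. If it is the right-hand side, then $X_n+\Lambda''^\perp$ contains a $G$-conjugate of $Z_n+Y_n$, with $Y_n\in\fg'$ nilpotent. Conjugating by $G'$, we may take $Y_n$ bounded, so that hypothesis is satisfied again. In either case, along a subsequence, one of our representatives $g$ has the property that $g\cdot Z''_n-Z_n$ is bounded. Upon replacing $\gamma$ by $\gamma_g$, we may, and do, assume that $G''=G'$ and that $X_n-Z_n$ is bounded. Write $\Lambda$ for $\Lambda''$.

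We now compute both sides of \eqref{eq:differ} for large $n$. For $Y\in\Lambda$, we have
\[
\Theta_{\sigma_n\otimes\chi_n}(\gamma\exp Y)=\chi_n(\gamma)\sum_{\OO'}c_{\OO'}(\sigma_n,\gamma)\,\hat\mu_{Z_n+\OO'}(Y),
\]
where the Fourier transforms are taken on $\fh'$. By Proposition \ref{prop:sample}(2), Remark \ref{rem:level}, and \eqref{eq:fourier}, the left-hand side is
\begin{equation}\label{eq:common}
|\det(\ad Z_n|_{W^\gamma})|^{-1/2}\,\WW_{Z_n}(\gamma)\,\chi_n(\gamma)\sum_{\OO'}c_{\OO'}(\sigma_n,\gamma)\,\mu_{Z_n+\OO'}(X_n+\Lambda^\perp).
\end{equation}

For the right-hand side, suppose that $hg^{-1}\cdot(Z_n+Y)$ lies in $X_n+\Lambda^\perp$, with $h\in H$ and $Y\in\fg'$ nilpotent. Then $hg^{-1}\in G'$, by Lemma \ref{lem:conj}(2). Thus only the trivial double coset contributes, and $H\cdot(Z_n+\OO')$ meets $X_n+\Lambda^\perp$ only in points of $Z_n+\OO'$. Put $d=|\det(\ad Z_n|_{W^\gamma})|$, and use the chart $(w,X)\mapsto\exp(w)\cdot X$ on $W^\gamma\times\fh'$. At a point $(0,X)$ with $X\in Z_n+\OO'$, the measure on $\fh$ is $d\cdot dw\,dX$, and the measure on the $H$-orbit is $d^{1/2}\cdot dw\,\mu_{Z_n+\OO'}$. So the restriction of $\mu_{H\cdot(Z_n+\OO')}$ to $X_n+\Lambda^\perp$ is $d^{-1/2}\mu_{Z_n+\OO'}$. The right-hand side of \eqref{eq:differ} therefore also equals \eqref{eq:common}, which is a contradiction.
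\end{proof}

\subsection{Consequences for arbitrary representations}

Corollary \ref{cor:all} gives Kim--Murnaghan-type expansions with no hypothesis on $p$, $G$, $\gamma$, or $\pi$. It also shows that \eqref{eq:main} computes all irreducible characters on any prescribed compact set, not only near one point.

\begin{cor}\label{cor:all}
\leavevmode
\begin{enumerate}
\item For each semisimple $\gamma\in G$, there is a neighbourhood of $0$ in $\fh$ on which every irreducible character of $G$ is given by a formula \eqref{eq:main}. In particular, on that neighbourhood, it is a finite combination of Fourier transforms of $H$-orbits whose semisimple parts lie in a single $G$-orbit.
\item Let $C\subseteq G$ be compact. The set $\mathcal P$ in Theorem \ref{thm:exhaust} can be chosen together with, for each $(G',\ell)\in\mathcal P$, finitely many pairs $(\gamma,\VV)$, such that the conjugates of the sets $\gamma\exp\VV$ cover $C$, and \eqref{eq:main} holds on each $\VV$ for all the representations that Theorem \ref{thm:exhaust} attaches to $(G',\ell)$.
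\end{enumerate}
\end{cor}

\begin{proof}
For (1), apply Theorem \ref{thm:exhaust} with the thresholds of Theorem \ref{thm:char}, and intersect the finitely many resulting neighbourhoods. For (2), fix $(G',\ell)$. The union of the conjugates of $\gamma\exp\VV$ is open, and contains every element with semisimple part $\gamma$. So finitely many of these unions cover $C$. Take for $m(G',\ell)$ the largest of the corresponding thresholds.
\end{proof}

Finally, near the identity, the irreducible characters of $G$ form finitely many families, in each of which only the semisimple parameter moves.

\begin{cor}
There are a neighbourhood $\VV$ of $0$ in $\fg$, and a finite set of pairs $(G',(c_{\OO'}))$, where $G'$ is a twisted Levi subgroup and $(c_{\OO'})$ is a vector indexed by its nilpotent orbits, with the following property. For every irreducible representation $\pi$ of $G$, there are such a pair and an element $Z\in\fz'$ with centraliser $G'$ for which
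\[
\Theta_\pi(\exp Y)=\sum_{\OO'}c_{\OO'}\,\hat\mu_{G\cdot(Z+\OO')}(Y)
\]
for all regular, semisimple $Y\in\VV$.
\end{cor}

\begin{proof}
We have $\WW_Z(1)=1$. By Corollary \ref{cor:all}(1), it suffices to show that, for fixed $G'$ and $K$, the vector $(c_{\OO'}(\sigma,1))$ takes finitely many values. By Lemma \ref{lem:lce}, the local character expansions of all the $\sigma$ are valid on one compact, open subgroup $K_1$. The functions $\hat\mu_{\OO'}\circ\log$ are linearly independent class functions on $K_1$. So the vector is determined by the multiplicities in $\sigma$ of finitely many fixed irreducible representations of $K_1$. These multiplicities are bounded, by uniform admissibility \cite{bernstein:tame}.
\end{proof}

\end{document}
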